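\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\HH{{\mathcal H}}
\newcommand\CC{{\mathcal C}}
\newcommand\LL{{\mathcal L}}
\newcommand\RR{{\mathbb R}}
\newcommand\Mink{{\mathbb M}}
\newcommand\gb{{\bar g}}
\newcommand\nb{{\bar\nabla}}
\newcommand\del{\partial}
\newcommand\ep{\varepsilon}
\newcommand\loc{{\mathrm{loc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Isometric immersions and positivity of the mass]
{Isometric immersions into the Minkowski spacetime\\
and positivity of the mass:\\ the optimal Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the positive mass theorem, asymptotically flat initial data obeying the dominant energy condition have nonnegative energy, and they can be immersed in the Minkowski spacetime exactly when the energy vanishes. We find the Sobolev exponent at which this statement breaks down. For time-symmetric data with a continuous metric of class $W^{1,p}$, it holds for every $p>2$, a threshold independent of the dimension. In dimension three, on manifolds with trivial second homology, it also holds for second fundamental forms in $L^p$ with trace in $L^3$. It fails for $p=2$: for every $n\geq3$ there is a continuous, asymptotically flat $W^{1,2}$ metric on $\RR^n$ with zero distributional scalar curvature and negative mass.
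\end{abstract}

\maketitle

\section{Introduction}

Consider a Riemannian manifold $(\HH,g)$ of dimension $n\geq3$ and a symmetric two-tensor field $K$ on $\HH$. We ask when $g$ and $K$ are the fundamental forms of an immersion of $\HH$ in the Minkowski spacetime $\Mink^{n+1}=(\RR^{n+1},\eta)$, and how little regularity is needed to decide this. We say that the data $(g,K)$ are \emph{of class $p$} if
$$
g\in C^0\cap W^{1,p}_\loc,\qquad K\in L^p_\loc .
$$

For $p>n$ and $\HH$ simply connected, LeFloch, C.~Mardare, and S.~Mardare \cite{LMM} proved that the Gauss and Codazzi equations are necessary and sufficient. In general relativity, however, one controls only the traces of these equations, namely the energy and momentum densities
$$
\mu=\tfrac12\big(R_g+(\tr K)^2-|K|^2\big),\qquad J=\dive K-d(\tr K),
$$
where $R_g$ is the scalar curvature. The criterion for immersion is then the positive mass theorem of Schoen and Yau \cite{SY} and Witten \cite{Witten}. For smooth asymptotically flat data with $\mu\geq|J|$, the total energy and momentum satisfy $E\geq|P|$, and the immersion exists if and only if $E=0$.

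The densities $\mu$ and $J$ are well-defined distributions as soon as $p\geq2$; see Geroch and Traschen \cite{GT} and LeFloch and C.~Mardare \cite{LM}. To our knowledge, the positive mass theorem for data of class $p$ has been available only for $p\geq n$. We show that the true threshold is $p=2$ and that it is not attained. Precise definitions are given in Section~\ref{prel}.

\begin{theorem}[Immersion of a spacelike hypersurface]
\label{main-one}
Let $\HH$ be an orientable three-manifold with $H_2(\HH,\mathbb Z)=0$, for instance $\RR^3$. Let $(g,K)$ be asymptotically flat data of class $p>2$, with $\tr K\in L^3_\loc$, that satisfy $\mu\geq|J|$ in the distributional sense. Then $E\geq|P|$. Furthermore, $E=0$ if and only if there is a map $\psi:\HH\to\Mink^4$, of class $W^{2,s}_\loc\cap W^{1,r}_\loc$ for all $s<p$ and $r<\infty$, with a future unit normal $\nu\in W^{1,s}_\loc$, such that
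\begin{equation}
\label{forms}
\eta(\del_i\psi,\del_j\psi)=g_{ij},\qquad \eta(\del_i\nu,\del_j\psi)=K_{ij}\qquad\text{a.e.}
\end{equation}
In that case $\psi$ can be taken to be a homeomorphism onto an entire graph over $\RR^3$.
\end{theorem}

Lee and LeFloch \cite{LL} introduced the distributional form of the positive mass theorem and proved it on spin manifolds for $K=0$ and $p=n$. Shibuya \cite{Shibuya} allowed $K\neq0$ at the same exponent. Our proof rests on the mass formula of Hirsch, Kazaras, and Khuri \cite{HKK}. The assumption on $\tr K$ is satisfied by maximal hypersurfaces. We do not know whether it, or the assumption on $H_2$, can be removed.

When $K=0$, a different argument dispenses with the assumption on $H_2$ and works in higher dimensions.

\begin{theorem}[Immersion of a time-symmetric hypersurface]
\label{main-two}
Let $g$ be a metric of class $C^0\cap W^{1,p}_\loc$, $p>2$, on a manifold $\HH$ of dimension $n\geq3$.

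{\rm(i)} If $\HH$ is closed and $R_g\geq\kappa$ in the distributional sense for a smooth function $\kappa$, then $g$ is the uniform limit as $t\to0$ of smooth metrics $g(t)$ with $R_{g(t)}\geq\kappa-Ct$. One can take $C=0$ if $\kappa$ is constant.

{\rm(ii)} Suppose that $n\leq7$ or that $\HH$ is spin. If $g$ is asymptotically flat and $R_g\geq0$ in the distributional sense, then $E\geq0$. Equality holds if and only if $(\HH,g)$ is isometric, as a metric space, to the Euclidean space $\RR^n$.
\end{theorem}

The first assumption in (ii) serves only to quote the smooth theorem, and the proof applies to any manifold on which the latter holds. Jiang, Sheng, and Zhang \cite{JSZ} obtained (i) for $p>n$ and constant $\kappa$. Like them, we use Simon's Ricci--DeTurck flow \cite{Simon} and the conjugate heat equation; see also \cite{BG,LT,MS} for this use of the flow. The new point is that solutions of the conjugate equation, which need not stay bounded when $p<n$, stay bounded in $L^r$ for an exponent $r$ as large as we wish.

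Our last result shows that both theorems are false for $p=2$.

\begin{theorem}[Vacuum data with negative mass]
\label{main-three}
For every $n\geq3$ there are asymptotically flat metrics $g$ and $\tilde g$ on $\RR^n$, of class $C^0\cap W^{1,2}_\loc$ and smooth outside a compact set of zero $(n-2)$-dimensional Hausdorff measure, with the following properties.

{\rm(i)} $R_g=0$ in the distributional sense on all of $\RR^n$, and $E(g)<0$.

{\rm(ii)} $R_{\tilde g}$ is a smooth nonnegative function which does not vanish identically, and $\tilde g$ is Euclidean outside a compact set.
\end{theorem}

Thus the vacuum constraint equations have solutions of negative energy among continuous metrics with square-integrable Christoffel symbols. The data $(\tilde g,0)$ have zero energy but violate the Gauss equation. Making $\tilde g$ periodic, one also gets a non-flat torus with nonnegative distributional scalar curvature.

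The metric $g$ is conformally flat, with a harmonic conformal factor that vanishes on a Cantor set. This mechanism for negative mass is that of the zero area singularities of Bray and Jauregui \cite{BJ}. What we show is that, for a Cantor set of barely positive capacity, a change of coordinates turns the singularity into one that the distributional curvature does not see. By contrast, Lee and Tam \cite{LT} proved that singular sets of Minkowski codimension greater than two are removable for continuous metrics. Counterexamples to removability for metrics that are merely bounded were found in dimensions $n\geq8$ by Cecchini, Frenck, and Zeidler \cite{CFZ}.

Section~\ref{prel} contains the definitions, a regularization lemma, and the results that we quote. The three theorems are then proved in Sections~\ref{spacelike}, \ref{symmetric}, and \ref{failure}.

\section{Notation and preliminaries}
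\label{prel}

Manifolds are smooth, connected, and without boundary, and $2\leq p<\infty$. The Euclidean metric is denoted by $e$, and $\omega$ is the area of the unit sphere of $\RR^n$.

The data $(g,K)$ are \emph{asymptotically flat} if the complement of a compact set, called the end, is diffeomorphic to the exterior of a ball, if the data are smooth there with $\mu$ and $J$ integrable, and if for some $q>(n-2)/2$
$$
\del^l(g-e)=O(|x|^{-q-l})\quad(l\leq2),\qquad \del^lK=O(|x|^{-q-1-l})\quad(l\leq1).
$$
The complement of each region $\{|x|>\Lambda\}$ is required to be compact, and is denoted by $\HH_\Lambda$. The energy and momentum are
$$
\aligned
E&=\frac1{2(n-1)\omega}\lim_{\Lambda\to\infty}\int_{|x|=\Lambda}(\del_jg_{ij}-\del_ig_{jj})\frac{x^i}{|x|},\\
P_i&=\frac1{(n-1)\omega}\lim_{\Lambda\to\infty}\int_{|x|=\Lambda}\big(K_{ij}-(\tr K)g_{ij}\big)\frac{x^j}{|x|}.
\endaligned
$$

Fix a smooth metric $\gb$ with connection $\nb$, and set $Z=(\nb g,K)$. If $Y$ is a vector field depending smoothly on $(x,g)$, each of the scalars $R_g$, $\mu$, and $J(Y)$ has the form
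\begin{equation}
\label{Q}
Q(g,K)=\dive_\gb\big(A(g)Z\big)+B(g,Z).
\end{equation}
Here $A(g)$ is linear, $B$ is a polynomial of degree at most two in $Z$, and all coefficients are smooth in $(x,g)$. For data of class $p$, this formula defines a distribution. It acts on compactly supported functions of $L^\infty\cap W^{1,2}$, continuously along bounded sequences with fixed support that converge in $W^{1,2}$. In particular, its sign is the same whether one integrates against $dV_\gb$ or, as in \cite{LL}, against $dV_g$.

The inequality $\mu\geq|J|$ means that $\mu+J(Y)\geq0$ for all smooth $Y$ with $|Y|_g\leq1$. By approximation it then holds for all such $Y$ of class $C^0\cap W^{1,2}_\loc$.

\begin{lemma}
\label{regul}
Let $(g,K)$ be of class $p$ and smooth outside a compact set. There are smooth data $(g_\delta,K_\delta)$, equal to $(g,K)$ outside a fixed compact set, with the following properties as $\delta\to0$.

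{\rm(i)} $g_\delta\to g$ in $C^0\cap W^{1,p}_\loc$ and $K_\delta\to K$ in $L^p_\loc$, and the convergence is locally smooth where the data are smooth. If $\tr_gK\in L^3_\loc$, then $\tr_{g_\delta}K_\delta\to\tr_gK$ in $L^3_\loc$.

{\rm(ii)} If $R_g\geq\kappa$ with $\kappa$ continuous, then $(\kappa-R_{g_\delta})_+\to0$ in $L^{p/2}$.

{\rm(iii)} If $\HH$ is parallelizable and $\mu\geq|J|$, then $(|J_\delta|-\mu_\delta)_+\to0$ in $L^{p/2}$.
\end{lemma}

\begin{proof}
Take a finite partition of unity $\chi_0,\chi_1,\dots$ such that the data are smooth near the support of $\chi_0$ and every other $\chi_\alpha$ has compact support in a chart. For a tensor field or distribution $f$, set
$$
Sf=\chi_0f+\sum_{\alpha\geq1}\chi_\alpha\,(f*\rho_\delta),
$$
where $\rho_\delta\geq0$ is a standard mollifier acting on the components in the chart $\alpha$. The operator $S$ preserves the sign of scalar distributions. We define
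$$
g_\delta=Sg,\qquad K_\delta=SK+\tfrac1n\big(S(\tr_gK)-\tr_{g_\delta}SK\big)g_\delta .
$$
Then $\tr_{g_\delta}K_\delta=S(\tr_gK)$, and (i) follows.

Write $f_\delta\sim0$ if $f_\delta\to0$ in $L^p_\loc\cap W^{1,p/2}_\loc$. This relation is preserved under multiplication by a smooth function $A(g_\delta)$ of $(x,g_\delta)$. If $f\in L^p_\loc$ is smooth near the support of $\chi_0$, then
\begin{equation}
\label{comm}
A(g_\delta)Sf-S\big(A(g)f\big)\sim0 .
\end{equation}
Indeed, $A(g)Sf-S(A(g)f)\sim0$ by the commutator lemma \cite[Lemma II.1]{DL}, applied in each chart. Also $(A(g_\delta)-A(g))Sf\sim0$, because locally $\|g_\delta-g\|_{L^p}=O(\delta)$ and $\|\nb Sf\|_{L^p}=o(1/\delta)$.

Next, since $\sum d\chi_\alpha=0$, the commutator $\nb Sf-S\nb f$ tends to zero in $L^p_\loc$, and even in $W^{1,p}_\loc$ if $f\in W^{1,p}_\loc$. With \eqref{comm}, this gives $(\nb g_\delta,K_\delta)-SZ\sim0$. Applying both facts to \eqref{Q}, in which the term $B$ converges in $L^{p/2}_\loc$, we find
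$$
Q(g_\delta,K_\delta)-S\,Q(g,K)\to0\quad\text{in }L^{p/2}.
$$
The choice $Q=R_g$ yields (ii). For (iii), let $X_a(g)$ be the orthonormal frame obtained from a smooth global frame by the Gram--Schmidt process, and set $J_a=J(X_a)$. We have $S\mu+\xi^aSJ_a\geq0$ for every unit vector $\xi\in\RR^n$, so that $S\mu\geq(\sum_a(SJ_a)^2)^{1/2}$. It remains to take $Q=\mu$ and $Q=J_a$.
\end{proof}

The next result is due to Hirsch, Kazaras, and Khuri \cite{HKK}. It requires no energy condition, and we may assume in it that $q<1$.

\begin{theorem}[Mass formula]
\label{hkk}
Let $(g,K)$ be smooth asymptotically flat data on an orientable three-manifold with $H_2(\HH,\mathbb Z)=0$, and let $a\in\RR^3$ be a unit vector. There are solutions $v$ and $u\in C^2$ of
$$
\Delta v=-\tr K,\qquad \Delta u+(\tr K)|\nabla u|=0
$$
such that $v=a\cdot x+O(|x|^{1-q})$, $u-v\to0$, and $\nabla u\to a$ at infinity. Moreover,
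\begin{equation}
\label{mass}
16\pi(E+a\cdot P)\geq\int_\HH\bigg(\frac{\big|\nabla^2u+|\nabla u|K\big|^2}{|\nabla u|}+2(\mu-|J|)|\nabla u|\bigg)dV_g .
\end{equation}
\end{theorem}

Suppose now that $\gb$ is complete and that its curvature is bounded together with all its derivatives. The Ricci--DeTurck flow is the equation
$$
\del_tg_{ij}=-2\Ric_{ij}+\nabla_iW_j+\nabla_jW_i,\qquad W^k=g^{ab}(\Gamma^k_{ab}-\bar\Gamma^k_{ab}).
$$
Set $h=g-\gb$ and $\LL=g^{ab}\nb_a\nb_b$. On functions, $\LL=\Delta_g+W\cdot\nabla$. As long as $h$ is small, the standard evolution equations give
\begin{gather}
\label{flow-h}
|\del_th-\LL h|\leq C(n)\big(|\nb h|^2+|\Ric_\gb|\big)+C(\gb)|h|,\\
\label{flow-R}
\del_tR-\LL R=2|\Ric|^2,\qquad \del_t\,dV_g=(\dive W-R)\,dV_g .
\end{gather}
The following result is due to Simon \cite{Simon}; for its last assertion see also \cite{ST}.

\begin{theorem}[Flow of a continuous metric]
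\label{simon}
For $0<\ep\leq\ep_0(n)$ there is $T=T(\gb,\ep)>0$ with the following property. Let $g_j$ be smooth metrics, equal to $\gb$ outside a compact set, with $|g_j-\gb|\leq\ep$ and $g_j\to g$ uniformly. Then each $g_j$ is the initial value of a smooth Ricci--DeTurck flow on $[0,T]$ with bounded derivatives, and
\begin{equation}
\label{simon-est}
|h|\leq C(n)\ep,\qquad |\nb^mh|\leq C_m\,t^{-m/2}.
\end{equation}
The constant $C_m$ depends only on $n$, $m$, and bounds for finitely many derivatives of the curvature of $\gb$. A subsequence converges locally smoothly for $t>0$ to a flow $g(t)$. As $t\to0$, $g(t)$ tends to $g$ locally uniformly, and in $C^2_\loc$ on any open set where $g_j\to g$ smoothly.
\end{theorem}

By rescaling $\gb$ and decreasing $T$, we may take $C_3=C_3(n)$. Interpolation in \eqref{simon-est} then gives $t^{1/2}|\nb h|+t|\nb^2h|\leq C(n)\ep^{1/3}$. After decreasing $T$ once more,
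\begin{equation}
\label{small-R}
|R|\leq\theta/t\quad\text{on }\HH\times(0,T],\qquad\text{where }\theta=C(n)\ep^{1/3}.
\end{equation}

\section{Immersion of a spacelike hypersurface}
\label{spacelike}

Throughout this section the assumptions of Theorem~\ref{main-one} are in force. We start with the necessity of the condition $E=0$.

\begin{lemma}
\label{direct}
If there is a map $\psi$ satisfying \eqref{forms} with the stated regularity, then $E=0$.
\end{lemma}

\begin{proof}
Differentiating the products of $\del_i\psi$ and $\nu$, we obtain the Pfaff system $\nabla^2\psi=K\nu$, $\del_i\nu=K_i^j\del_j\psi$. On the end its coefficients are smooth, hence so is $\psi$, and the Gauss equation gives $|\Ric|\leq C|K|^2=O(|x|^{-2q-2})$. Now $E$ is a constant multiple of
$$
\lim_{\Lambda\to\infty}\int_{|x|=\Lambda}\big(\Ric-\tfrac12R_g\,g\big)\big(x,x/|x|\big);
$$
see \cite{MT}. This limit is zero because $2q>n-2$.
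\end{proof}

For the converse, fix a unit vector $a$. Let $u_\delta$ and $v_\delta$, $0<\delta\leq\delta_0$, be the functions that Theorem~\ref{hkk} associates with the data $(g_\delta,K_\delta)$ of Lemma~\ref{regul}. Near infinity, $v_\delta-v_{\delta_0}$ is $g$-harmonic and $O(|x|^{1-q})$, so it has a finite limit \cite{Bartnik}. After adding a constant to $u_\delta$, we may therefore assume that $w_\delta:=u_\delta-u_{\delta_0}$ tends to zero at infinity.

\begin{lemma}
\label{bounds}
The family $u_\delta$ is bounded in $W^{1,r}_\loc\cap W^{2,s}_\loc$ for all $r<\infty$ and $s<p$, and $\nabla u_\delta\to a$ at infinity uniformly in $\delta$.
\end{lemma}

\begin{proof}
For $\Lambda$ large and $|x|\geq\Lambda$, we have $|\Delta w_\delta|\leq|\tr K||\nabla w_\delta|$, whereas $\phi=|x|^{-1/2}$ satisfies $\Delta\phi+|\tr K||\nabla\phi|<0$. Therefore
\begin{equation}
\label{barrier}
|w_\delta|\leq(\Lambda/|x|)^{1/2}\sup_{|x|=\Lambda}|w_\delta|\qquad\text{for }|x|\geq\Lambda .
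\end{equation}
The maximum principle for $u_\delta$ then gives
$$
\sup_{\HH_{4\Lambda}}|u_\delta|=\sup_{|x|=4\Lambda}|u_\delta|\leq C+\tfrac12\sup_{\HH_{4\Lambda}}|u_\delta|.
$$
So $u_\delta$ is locally bounded, uniformly in $\delta$. By \eqref{barrier} and interior estimates, $|\nabla w_\delta|\leq C|x|^{-3/2}$ near infinity, which proves the last assertion.

In a chart, the equation for $u_\delta$ reads
$$
L_\delta u_\delta:=\dive(\alpha_\delta\,\del u_\delta)-b_\delta\cdot\del u_\delta=0,\qquad |b_\delta|\leq C|\tr_{g_\delta}K_\delta|,
$$
with $\alpha_\delta=g_\delta^{-1}\sqrt{\det g_\delta}$. Testing with $\zeta^2u_\delta$, where $\zeta$ is a cut-off function, bounds $\del u_\delta$ in $L^2_\loc$.

Let $r\geq6$ and $1/r_*=1/r+1/3$. If $w$ is supported in a ball whose radius is small, depending on $r$ but not on $\delta$, and if $L_\delta w=\dive F+f$, then
$$
\|\del w\|_{L^r}\leq C\big(\|F\|_{L^r}+\|f\|_{L^{r_*}}\big).
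$$
For constant $\alpha_\delta$ and $b_\delta=0$, this follows from the Calder\'on--Zygmund and Sobolev inequalities. In general the additional terms are absorbed in the left-hand side, since by Lemma~\ref{regul}(i) the oscillation of $\alpha_\delta$ and the $L^3$ norm of $b_\delta$ are uniformly small on small balls. We apply this to $w=\zeta u_\delta$, for which
$$
F=u_\delta\alpha_\delta\,\del\zeta,\qquad f=\alpha_\delta\,\del\zeta\cdot\del u_\delta-u_\delta\,b_\delta\cdot\del\zeta .
$$
The choice $r=6$, $r_*=2$ bounds $\del u_\delta$ in $L^6_\loc$. Since $r_*<3$ always, a second application bounds it in every $L^r_\loc$.

Finally, $|g_\delta^{ij}\del_i\del_ju_\delta|\leq C(|\del g_\delta|+|K_\delta|)|\del u_\delta|$ is bounded in $L^s_\loc$ for $s<p$. The coefficients $g_\delta^{ij}$ being equicontinuous, the $W^{2,s}$ estimate follows.
\end{proof}

\begin{lemma}
\label{inequality}
One has $E\geq|P|$. If $E=0$, then for each unit vector $a$ there is a function $u_a$, of class $W^{1,r}_\loc\cap W^{2,s}_\loc$ for all $r<\infty$ and $s<p$, such that
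\begin{equation}
\label{hessian}
\nabla^2u_a=-|\nabla u_a|\,K\quad\text{a.e.},\qquad \nabla u_a\to a\quad\text{at infinity.}
\end{equation}
\end{lemma}

\begin{proof}
An orientable three-manifold is parallelizable. Hence $f_\delta=(|J_\delta|-\mu_\delta)_+$ tends to zero in $L^{p/2}$, and it is supported in a fixed compact set. Since $p>2$, Lemma~\ref{bounds} with $r=p/(p-2)$ shows that $\int f_\delta|\nabla u_\delta|\to0$. The regularization changes neither $E$ nor $P$. Thus \eqref{mass} gives, with $H_\delta=\nabla^2u_\delta+|\nabla u_\delta|K_\delta$ computed for $g_\delta$,
$$
16\pi(E+a\cdot P)\geq\limsup_{\delta\to0}\int_\HH\frac{|H_\delta|^2}{|\nabla u_\delta|}\,dV_{g_\delta}\geq0 .
$$
As $a$ is arbitrary, $E\geq|P|$.

If $E=0$, then $P=0$, and $H_\delta\to0$ in $L^1_\loc$ by the Cauchy--Schwarz inequality. Along a subsequence, $u_\delta$ converges weakly in $W^{2,s}_\loc$ and strongly in $W^{1,r}_\loc$. The Christoffel symbols of $g_\delta$ and the tensors $K_\delta$ converge in $L^p_\loc$, so the limit satisfies \eqref{hessian}.
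\end{proof}

The immersion is assembled from four of these functions.

\begin{lemma}
\label{converse}
If $E=0$, there is a map $\psi$ with all the properties listed in Theorem~\ref{main-one}.
\end{lemma}

\begin{proof}
By \eqref{hessian} and the chain rule, the pair $(N,u)=(|\nabla u_a|,u_a)$ solves the linear system
\begin{equation}
\label{pfaff}
\nabla^2u=-NK,\qquad dN=-K(\nabla u,\cdot).
\end{equation}
For any two solutions with this integrability, the product rule shows that $-NN'+g(\nabla u,\nabla u')$ has zero derivative, and so is constant.

Let $a_1,a_2,a_3$ be the canonical basis of $\RR^3$. Let $(N^0,\psi^0)$ be the half-sum of the pairs associated with $a_1$ and $-a_1$, and let $(N^i,\psi^i)$ be the pair associated with $a_i$ minus $(N^0,\psi^0)$. At infinity, $(N^0,\nabla\psi^0)\to(1,0)$ and $(N^i,\nabla\psi^i)\to(0,a_i)$. Consequently,
$$
-N^\alpha N^\beta+g(\nabla\psi^\alpha,\nabla\psi^\beta)=\eta^{\alpha\beta}\quad\text{a.e.},\qquad 0\leq\alpha,\beta\leq3 .
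$$
In a $g$-orthonormal frame, this says that the square matrix $F=[N\ d\psi]$ satisfies $F\eta F^T=\eta$, and hence $F^T\eta F=\eta$. Thus $\psi^*\eta=g$, and $N$ is a unit normal, which is future-directed since $N^0\geq0$. By \eqref{pfaff}, the relations \eqref{forms} hold with $\nu=-N$. Reversing time in $\Mink^4$ makes $\nu$ future-directed.

It remains to show that $y=(\psi^1,\psi^2,\psi^3)$ is a homeomorphism onto $\RR^3$. Orient $\HH$ by the coordinates of the end. As $y=x+o(|x|)$ at infinity, $y$ is proper and has degree one. The function $\det F=\pm1$ belongs to $W^{1,1}_\loc$, so it equals $1$. Cramer's rule and the identity $y^*e=g+d\psi^0\otimes d\psi^0$ give
$$
\det dy=N^0\geq1,\qquad |dy|=N^0,
$$
where $|dy|$ is the operator norm. The distortion $|dy|^3/\det dy$ therefore lies in every $L^r_\loc$. By \cite{VM}, a nonconstant map of class $W^{1,3}_\loc$ in dimension three, with nonnegative Jacobian and distortion in $L^r_\loc$ for some $r>2$, is open. By the degree formula, almost every point of $\RR^3$ has exactly one preimage under $y$. An open map with this property is injective, and $y$ is onto because its degree is not zero.
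\end{proof}

Lemmas~\ref{direct}, \ref{inequality}, and \ref{converse} together prove Theorem~\ref{main-one}.

\section{Immersion of a time-symmetric hypersurface}
\label{symmetric}

Suppose first that $\HH$ is closed and that $R_g\geq\kappa$. Set $r=p/(p-2)$, and choose $\ep$ so small that the number $\theta$ in \eqref{small-R} satisfies
\begin{equation}
\label{choice}
r\,\theta<1 .
\end{equation}
Choose a smooth metric $\gb$ with $|g-\gb|\leq\ep/2$. Let $g_\delta(t)$, $0\leq t\leq T$, be the flow issued from the metric $g_\delta$ of Lemma~\ref{regul}. In the next three lemmas, integrals are taken with respect to $dV_\gb$, and constants are independent of $\delta$.

\begin{lemma}
\label{energy}
If $\ep$ is smaller than a dimensional constant, then $h=g_\delta(t)-\gb$ satisfies $\int|\nb h|^2\leq C$ on $[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{flow-h}, $\del_th=\bar\Delta h+f$ with $|f|\leq C(n)(\ep|\nb^2h|+|\nb h|^2)+C$. Hence
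$$
\frac d{dt}\int|\nb h|^2=-2\int\bar\Delta h\cdot\del_th\leq-\int|\bar\Delta h|^2+\int|f|^2 .
$$
Since $|h|\leq C(n)\ep$, integration by parts gives
$$
\int|\nb h|^4\leq C(n)\ep^2\int|\nb^2h|^2,\qquad
\int|\nb^2h|^2\leq\int|\bar\Delta h|^2+C\int\big(1+|\nb h|^2\big).
$$
For small $\ep$ we obtain $\frac d{dt}\int|\nb h|^2\leq C\int(1+|\nb h|^2)$, and Gronwall's lemma concludes.
\end{proof}

The following estimate is the heart of the argument.

\begin{lemma}
\label{adjoint}
Let $0<t_1\leq T$ and let $\varphi>0$ be a smooth function. The solution $w>0$ of
$$
\del_tw+\nb_a\nb_b\big(g_\delta^{ab}(t)\,w\big)=0\quad\text{on }\HH\times[0,t_1],\qquad w(t_1)=\varphi,
$$
satisfies $\|w(0)\|_{L^r}\leq C$.
\end{lemma}

\begin{proof}
Define $v$ by $v\,dV_{g_\delta(t)}=w\,dV_\gb$. In view of $\LL=\Delta+W\cdot\nabla$ and \eqref{flow-R}, it solves
$$
-\del_tv=\Delta v-W\cdot\nabla v-Rv .
$$
The maximum principle and \eqref{small-R} give $\max v(t)\leq(t_1/t)^\theta\max v(t_1)$. Thus $w\leq Ct^{-\theta}$.

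We now insert this crude bound in an energy estimate:
$$
\aligned
-\frac d{dt}\int w^r
&=-r(r-1)\int w^{r-2}\,\nb_aw\,\big(g_\delta^{ab}\,\nb_bw+w\,\nb_bg_\delta^{ab}\big)\\
&\leq C\int w^r|\nb h|^2\leq C\,t^{-r\theta},
\endaligned
$$
by Young's inequality and Lemma~\ref{energy}. The right-hand side is integrable on $(0,t_1)$ thanks to \eqref{choice}.
\end{proof}

\begin{lemma}
\label{preserved}
The limit flow $g(t)$ of Theorem~\ref{simon} satisfies $R_{g(t)}\geq\kappa-C_\kappa t$, where $C_\kappa=C(n)\max|\nb^2\kappa|$.
\end{lemma}

\begin{proof}
By \eqref{flow-R}, the function $f=R_{g_\delta(t)}-\kappa+C_\kappa t$ satisfies $\del_tf-\LL f\geq0$. With $w$ as in Lemma~\ref{adjoint}, the integral $\int fw$ is therefore nondecreasing in time, and
$$
\int f(t_1)\,\varphi\geq\int(R_{g_\delta}-\kappa)\,w(0)\geq-\|(\kappa-R_{g_\delta})_+\|_{L^{p/2}}\,\|w(0)\|_{L^r}.
$$
The right-hand side tends to zero by Lemmas~\ref{regul}(ii) and \ref{adjoint}. Since $\varphi>0$ and $t_1$ are arbitrary, the claim follows.
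\end{proof}

This establishes part (i) of Theorem~\ref{main-two}. From now on, $\HH$ is as in part (ii). We combine (i) with the conformal deformations of \cite{SY} and with the smooth positive mass theorem \cite{Schoen,SY,Witten}. The latter states that a smooth asymptotically flat metric on $\HH$ with $R\geq0$ has $E\geq0$, with equality only for the Euclidean space.

\begin{lemma}
\label{conformal}
Let $g$ be asymptotically flat and of class $C^0\cap W^{1,p}_\loc$, $p>2$. Suppose that $R_g\geq\kappa$, where $\kappa$ is smooth and supported in $\HH_\Lambda$, with $\Lambda$ large. If $\max|\kappa|\leq1/C$, then
\begin{equation}
\label{lower}
2(n-1)\omega\,E(g)\geq\int\kappa\,dV_g-C\max|\kappa|^2 .
\end{equation}
The constant $C$ depends only on the Sobolev constant of $g$ and the volume of $\HH_{3\Lambda}$.
\end{lemma}

\begin{proof}
Assume first that $g$ is smooth, and allow $\kappa$ to be supported in $\HH_{3\Lambda}$. As in \cite{SY}, the equation $\frac{4(n-1)}{n-2}\Delta u=\kappa u$ has a positive solution tending to $1$ at infinity, and $\|u-1\|_{L^{2n/(n-2)}}\leq C\max|\kappa|$. The metric $u^{4/(n-2)}g$ has nonnegative scalar curvature and energy $E(g)-(2(n-1)\omega)^{-1}\int\kappa u\,dV_g$. The smooth theorem gives \eqref{lower}.

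In the general case, regard $\HH_{3\Lambda}$ as a domain in a closed manifold and extend $g$ smoothly. Extend $\kappa|_{\HH_{2\Lambda}}$ to a smooth lower bound for the scalar curvature of this extension. The metrics $g(t)$ of Lemma~\ref{preserved} converge to $g$ uniformly, and in $C^2$ on $\{\Lambda\leq|x|\leq2\Lambda\}$. Interpolating between $g(t)$ and $g$ in this annulus, we obtain smooth metrics $g_j$ on $\HH$ such that
\begin{equation}
\label{gj}
g_j\to g\ \text{ uniformly},\qquad g_j=g\ \text{ outside }\HH_{2\Lambda},\qquad R_{g_j}\geq\kappa-\zeta/j,
\end{equation}
where $\zeta$ is a cut-off function equal to $1$ on $\HH_{2\Lambda}$ and supported in $\HH_{3\Lambda}$. We apply the smooth case to $g_j$ and let $j\to\infty$.
\end{proof}

Taking $\kappa=0$ gives $E\geq0$. If $(\HH,g)$ is isometric to $\RR^n$, then $g$ is flat on the end, and $E=0$ by the formula used in Lemma~\ref{direct}. The next lemma finishes the proof of Theorem~\ref{main-two}.

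\begin{lemma}
If $R_g\geq0$ and $E(g)=0$, then $(\HH,g)$ is isometric to $\RR^n$.
\end{lemma}

\begin{proof}
Let $0\leq\chi\leq1$ be smooth with compact support in the end. Applying \eqref{lower} with $\kappa=s\chi R_g$ and letting $s\to0^+$, we find that $R_g=0$ on the end. Next, let $k$ be a smooth symmetric tensor with compact support in the end. We apply \eqref{lower} to $g+sk$, with $\kappa=R_{g+sk}$ on the end and $\kappa=0$ elsewhere. This gives
$$
0\geq-s\int\langle\Ric_g,k\rangle\,dV_g-Cs^2
$$
for small $s$ of either sign. So $g$ is Ricci-flat on the end. In particular, all derivatives of its curvature are bounded near infinity.

Given a small $\ep$, choose a smooth metric $\gb$ that equals $g$ outside a compact set and satisfies $|g-\gb|\leq\ep/2$. We run the flow of Theorem~\ref{simon} on $\HH$, starting from the metrics \eqref{gj} with $\kappa=0$. By \eqref{flow-R} and the maximum principle, the bound $R\geq-1/j$ is preserved. By \eqref{flow-h},
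$$
(\del_t-\LL)|h|^2\leq C|h|^2+C|\Ric_\gb| ,
$$
and both $\Ric_\gb$ and $h(0)$ are supported in a fixed compact set. Let $d$ be a smooth function equal to $|x|$ near infinity. Comparison with $A\exp(At-d)$, for $A$ large, shows that $h$ decays exponentially, uniformly in $j$. By \eqref{simon-est} and interpolation, so do the derivatives of $h(T)$.

The limit $g(T)$ is thus smooth and asymptotically flat, with $R\geq0$ and $E=0$. It is therefore Euclidean, and $|g(T)-g|\leq C(n)\ep$. We have obtained a $(1+C(n)\ep)$-bi-Lipschitz map of $(\HH,g)$ onto $\RR^n$ for every small $\ep$. Ascoli's theorem yields an isometry.
\end{proof}

\section{Failure of the immersion theorems at the exponent two}
\label{failure}

We begin by constructing a Cantor set whose capacity, at the $k$-th scale, is only about $k^{-1/2}$ times that of a ball. For a large integer $L$, define radii $r_k$ by
$$
L^k\,r_k^{n-2}=\exp\sqrt k,\qquad k\geq0 .
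$$
Then $r_0=1$ and $L^{-1/(n-2)}\leq r_{k+1}/r_k\leq\rho:=(3/L)^{1/(n-2)}$. Since $L\rho^n=3\rho^2$ is small, we can fix $L$ and points $z_1,\dots,z_L$ such that the closed balls $\bar B(z_i,4\rho)$ are disjoint and contained in $B(0,1/2)$.

For words $I$ in the letters $1,\dots,L$, of length $|I|=k$, set
$$
x_\emptyset=0,\qquad x_{Ii}=x_I+r_kz_i,\qquad B_I=B(x_I,r_k),\qquad \Omega_I=\bar B_I\setminus\bigcup_iB_{Ii}.
$$
The dilated balls $4B_I$ of a given generation are disjoint, and $4\bar B_{Ii}\subset\frac12B_I$. Let
$$
\CC_k=\bigcup_{|I|=k}\bar B_I,\qquad \CC=\bigcap_k\CC_k .
$$
On $\Omega_I$ the distance to $\CC$ is comparable to $r_k$, and any two points of $\Omega_I$ are joined in $\Omega_I$ by a path of length at most $Cr_k$. Positive harmonic functions on $\RR^n\setminus\CC$ therefore obey Harnack's inequality on $\Omega_I$ with a constant independent of $I$.

\begin{lemma}
\label{potential}
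There is a continuous function $u:\RR^n\to[0,1)$ that vanishes on $\CC$, is positive and harmonic elsewhere, and satisfies $u=1-a|x|^{2-n}+O(|x|^{1-n})$ with $a>0$. It belongs to $W^{1,2}_\loc$, and the numbers $u_I=\max_{\bar B_I}u$ satisfy
\begin{equation}
\label{content}
\sum_{|I|=k}u_I^2\,r_k^{n-2}\to0\qquad\text{as }k\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
For $|I|=k$, let $m_I$ be the probability measure on $\CC\cap B_I$ that gives mass $L^{k-j}$ to each ball of generation $j\geq k$ inside $B_I$. Let $V_I$ be its Green potential in $B_I$. A ball of radius $r_j$ meets at most one ball of generation $j$. Hence
\begin{equation}
\label{VI}
V_I\leq C\sum_{j\geq k}L^{k-j}r_j^{2-n}=Cr_k^{2-n}\sum_{j\geq k}\exp\big(\sqrt k-\sqrt j\big)\leq C\sqrt{k+1}\;r_k^{2-n}.
\end{equation}
On the other hand, $V_I\geq c\,r_k^{2-n}$ on $\frac12B_I$.

Let $u^l$ be the function that vanishes on $\CC_l$, is harmonic elsewhere, and tends to $1$ at infinity. For $k<l$, the maximum principle in $B_I\setminus\CC_l$ gives
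$$
u^l\leq\Big(1-\frac{V_I}{\sup V_I}\Big)\max_{\bar B_I}u^l\qquad\text{in }B_I .
$$
Thus $\max_{\CC_{k+1}}u^l\leq(1-c/\sqrt{k+1})\max_{\CC_k}u^l$. The sequence $u^l$ increases to a function $u$, harmonic outside $\CC$, with
\begin{equation}
\label{decay}
1-|x|^{2-n}\leq u\leq1,\qquad u\leq\exp(-c\sqrt k)\quad\text{on }\CC_k .
\end{equation}
So $u$ is continuous and vanishes on $\CC$, and $0<u<1$ on the connected set $\RR^n\setminus\CC$. Being bounded and subharmonic, it lies in $W^{1,2}_\loc$. The function $1-u$ is the Newtonian potential of the finite measure $\sigma=\Delta u\neq0$, whence $a>0$.

In $B_I$, write $u$ as the harmonic extension of its boundary values minus the Green potential of $\sigma$. The first term is at least $c\,u_I$, by Harnack's inequality on $\Omega_I$. Integrating against $m_I$, on whose support $u=0$, and using \eqref{VI}, we get
$$
c\,u_I\leq\int_{B_I}V_I\,d\sigma\leq C\sqrt{k+1}\;r_k^{2-n}\,\sigma(B_I).
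$$
By \eqref{decay}, the sum in \eqref{content} is at most $C\sqrt{k+1}\exp(-c\sqrt k)\,\sigma(\CC)$.
\end{proof}

Although $u$ tends to zero on $\CC$, its logarithm is almost constant at each small scale.

\begin{lemma}
\label{slow}
The numbers $\theta_I=r_{|I|}\max_{\Omega_I}|\del\log u|$ tend to zero as $|I|\to\infty$, and
\begin{equation}
\label{sum}
\sum_I\theta_I^2\,u_I^2\,r_{|I|}^{n-2}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Harnack's inequality and the mean value property, the term of index $I$ in \eqref{sum} is at most $C\int|\del u|^2$, the integral being taken over the $c\,r_{|I|}$-neighborhood of $\Omega_I$. These neighborhoods have bounded overlap, which proves \eqref{sum}.

Consider a sequence of words $I$ with $k=|I|\to\infty$, and the subharmonic functions $v_I(x)=u(x_I+r_kx)/u_I$. Since $u_{I'}\leq Cu_{I'i}$ for every word $I'$ and letter $i$, we have $u\leq C^lu_I$ on the ancestor of $B_I$ of generation $k-l$. So $v_I$ is locally bounded, uniformly in $I$, and by Caccioppoli's inequality it is bounded in $W^{1,2}_\loc$. Let $v\geq0$ be a weak limit. We claim that $v$ is harmonic on all of $\RR^n$.

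Fix a smooth function $0\leq\chi\leq1$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. With $l=\lfloor\sqrt k\rfloor$, set
$$
\zeta_I(x)=\frac1l\sum_{j=k+1}^{k+l}\ \sum_{|I'|=j}\chi\Big(\frac{x_I+r_kx-x_{I'}}{r_j}\Big).
$$
This function equals $1$ near the zero set of $v_I$. It is supported in the rescaled balls of generation $k$, which are disjoint unit balls. The gradients of its terms have disjoint supports, so on each of these unit balls
$$
\int|\del\zeta_I|^2\leq\frac C{l^2}\sum_{j=k+1}^{k+l}\exp\big(\sqrt j-\sqrt k\big)\leq\frac Cl .
$$
Thus $\zeta_I\to0$ in $W^{1,2}_\loc$. For a test function $\varphi$, we deduce that
$$
\int\del v_I\cdot\del\varphi=\int\del v_I\cdot\del(\zeta_I\varphi)\to0 ,
$$
which is the claim.

By Liouville's theorem, $v$ is constant. The functions $v_I$ are harmonic in a neighborhood of fixed width of the rescaled set $\Omega_I$, and they satisfy $v_I\geq c$ on that set. Interior estimates now give $\theta_I\to0$.
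\end{proof}

On $\RR^n\setminus\CC$, the metric $u^{4/(n-2)}e$ is scalar-flat and has energy $-2a$. It degenerates on $\CC$, but this is an effect of the coordinates.

\begin{lemma}
\label{chart}
There is a homeomorphism $\Phi$ of $\RR^n$, equal to the identity outside a compact set, which maps $\RR^n\setminus\CC$ diffeomorphically onto the complement of $\Sigma:=\Phi(\CC)$, and has the following properties. The set $\Sigma$ has zero $(n-2)$-dimensional Hausdorff measure. The metric
$$
g=\Phi_*\big(u^{4/(n-2)}e\big)\ \text{ outside }\Sigma,\qquad g=e\ \text{ on }\Sigma,
$$
is of class $C^0\cap W^{1,2}_\loc$, and $R_g=0$ in the distributional sense on $\RR^n$.
\end{lemma}

\begin{proof}
Let $\lambda_I=u_I^{2/(n-2)}<1$. Since $u_I$ and $u_{Ii}$ are values of $u$ on $\del\Omega_I$, we have $|\lambda_{Ii}/\lambda_I-1|\leq C\theta_I$. With $\chi$ as above, define
$$
\Psi_k(x)=x+\sum_{|I|=k}\sum_i\Big(\frac{\lambda_{Ii}}{\lambda_I}-1\Big)\,\chi\Big(\frac{x-x_{Ii}}{r_{k+1}}\Big)\,(x-x_{Ii}).
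$$
This map is the identity outside the balls $\frac12B_I$, $|I|=k$. It is a homothety of ratio $\lambda_{Ii}/\lambda_I$ on $B_{Ii}$, and
\begin{equation}
\label{Psi}
|\del\Psi_k-\mathrm{Id}|+r_k|\del^2\Psi_k|\leq C\theta_I\qquad\text{on }\bar B_I .
\end{equation}
By Lemma~\ref{slow}, there is $k_0$ such that, for $k\geq k_0$, $\Psi_k$ is a diffeomorphism preserving each of these balls $B_I$.

Let $\Phi_{k_0}$ be a diffeomorphism that is a homothety of ratio $\lambda_I$ on $B_I$ for each word of length $k_0$, and is the identity outside the balls $3B_I$. It is obtained by a radial contraction in each of them. Set $\Phi_{k+1}=\Phi_k\circ\Psi_k$. By induction, $\Phi_k(x)=\lambda_Ix+b_I$ on $B_I$ when $|I|=k$. All later maps $\Phi_j$ agree with $\Phi_k$ outside $\CC_k$, and they send $B_I$ onto one and the same ball $B_I'$, of radius $r_I'=\lambda_Ir_k\leq r_k$. Hence the maps $\Phi_k$ and their inverses converge uniformly. The limit $\Phi$ is a homeomorphism, and a diffeomorphism outside $\CC$.

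On $\Omega_I$, with $|I|=k\geq k_0$, we have $\Phi=\lambda_I\Psi_k+b_I$. The matrix of $g$ is therefore given there by
$$
g\circ\Phi=(u/u_I)^{4/(n-2)}\,(\del\Psi_k)^{-T}(\del\Psi_k)^{-1}.
$$
From \eqref{Psi} and the definition of $\theta_I$, it follows that
$$
|g-e|+r_I'\,|\del g|\leq C\theta_I\quad\text{on }\Phi(\Omega_I),\qquad
\int_{\Phi(\Omega_I)}|\del g|^2\leq C\,\theta_I^2\,u_I^2\,r_k^{n-2}.
$$
By Lemma~\ref{slow}, $g$ is continuous on $\RR^n$ and $\del g\in L^2(\RR^n\setminus\Sigma)$.

The balls $B_I'$ of generation $k$ cover $\Sigma$, and \eqref{content} says that $\sum_{|I|=k}(r_I')^{n-2}\to0$. This proves the statement on the Hausdorff measure. It also provides Lipschitz functions $0\leq\xi_k\leq1$, equal to $1$ near $\Sigma$, that tend to zero in $W^{1,2}$: take the maximum of standard cut-off functions of the balls $B_I'$. The fields $(1-\xi_k)g$ are bounded in $W^{1,2}_\loc$ and converge to $g$ in $L^2_\loc$, so $g\in W^{1,2}_\loc(\RR^n)$.

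Finally, let $\varphi$ be a test function. Then $(1-\xi_k)\varphi$ is supported where $g$ is smooth and scalar-flat, and it converges to $\varphi$ boundedly and in $W^{1,2}$. By the continuity property noted after \eqref{Q},
$$
\langle R_g,\varphi\rangle=\lim_{k\to\infty}\langle R_g,(1-\xi_k)\varphi\rangle=0 .
$$
\end{proof}

Near infinity $g=u^{4/(n-2)}e$, so $g$ is asymptotically flat with $E(g)=-2a<0$. This is part (i) of Theorem~\ref{main-three}.

For part (ii) we use a device of Lohkamp \cite{Lohkamp}. Choose $u_\emptyset<t_0<t_1<1$ and a smooth, concave, nondecreasing function $F$ that is the identity on $[0,t_0]$ and is constant on $[t_1,1]$. The metric
$$
\tilde g=\Phi_*\big(F(u)^{4/(n-2)}e\big)
$$
coincides with $g$ near $\Sigma$. Outside $\CC$, the function $\Delta F(u)=F''(u)|\del u|^2$ is nonpositive and not identically zero. Hence $R_{\tilde g}$ is smooth, nonnegative, and not identically zero. Outside a compact set, $\tilde g$ is a constant multiple of $e$, and a dilation of the coordinates makes the constant equal to $1$. The proof of Theorem~\ref{main-three} is complete.

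\end{document}
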